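\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Chern-Hamilton flow]{The Chern-Hamilton flow and the torsion of compatible metrics on arbitrary contact manifolds}
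\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behaviour of the Chern-Hamilton heat flow on every closed contact manifold, in any dimension. The flow exists for all time, and its torsion converges to the Oseledets decomposition of the Reeb flow. On K-contact manifolds the metrics themselves converge smoothly. Consequently, the infimum of the Chern-Hamilton energy is always eight times the integral of the sum of the squared positive Lyapunov exponents, which answers a question of Hozoori. We then use the flow to prescribe the Ricci curvature in the Reeb direction. For nowhere vanishing torsion, and apart from a borderline case, the only obstructions are the Lyapunov exponents and, in dimension three, the Euler class.
\end{abstract}

\maketitle

\section{Introduction}

A contact form carries an infinite-dimensional family of natural Riemannian metrics. Since the work of Blair and of Chern and Hamilton in the 1980s, two problems have guided their study: to single out a best metric in this family, and to understand how the curvature of these metrics is constrained by the contact structure and by the Reeb dynamics (see \cite{blair,ch}). Throughout, $(M,\alpha)$ is a closed connected contact manifold of dimension $2n+1$, with contact structure $\zeta=\ker\alpha$, Reeb field $R$ and Reeb flow $\Phi_s$. All data are $C^\infty$.

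\begin{definition}
A Riemannian metric $g$ is \emph{compatible} with $\alpha$ if $g(R,\cdot)=\alpha$ and $\frac12d\alpha=g(\cdot,\phi\,\cdot)$ for an endomorphism $\phi$ with $\phi^2=-I+\alpha\otimes R$. Its \emph{torsion} is $\tau=\cL_Rg$. We call $\alpha$ \emph{K-contact} if some compatible metric has $\tau=0$. For $n=1$ this is the Sasakian case.
\end{definition}

All compatible metrics have the same volume form $\vol$, a constant multiple of $\alpha\wedge(d\alpha)^n$. The \emph{Chern-Hamilton energy} is
\[
E(g)=\int_M|\tau|_g^2\,\vol .
\]
Its Euler-Lagrange equation, found by Tanno \cite{tanno}, is $\Theta(g)=0$, where $\Theta(g)=\nabla_R\tau-2\tau(\phi\,\cdot,\cdot)$. Up to a rescaling of time, the negative gradient flow of $E$ is
\begin{equation}\label{flow}
\partial_tg=\Theta(g).
\end{equation}
We call it the \emph{Chern-Hamilton flow}. It is a degenerate heat equation, since it diffuses only along the Reeb orbits. Chern and Hamilton \cite{ch} proposed to obtain the optimal metric as the limit of such a flow, and conjectured that this metric exists when the Reeb orbits of a $3$-manifold form a Seifert foliation. Rukimbira \cite{ruk} proved its existence in that case without using the flow.

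For a general contact form there is no optimal metric. Mitsumatsu, Peralta-Salas and Slobodeanu \cite{mps}, and independently Hozoori \cite{hozo2}, proved that for $n=1$ a critical metric exists only if $\alpha$ is Sasakian or the Reeb flow is algebraic Anosov. Hozoori also computed $\inf E$ for Anosov Reeb flows on $3$-manifolds. In our normalization it equals $8h^2\Vol(M)$, where $h$ is the entropy of the normalized volume. He asked whether this formula holds on every contact $3$-manifold. Thus the variational problem was open for all contact forms outside these special classes.

\begin{question}
On an arbitrary closed contact manifold, what is the infimum of $E$, and what does the Chern-Hamilton flow converge to?
\end{question}

To state the answer, let $S$ be the symmetric endomorphism of $\zeta$ with $\tau=2g(S\cdot,\cdot)$. It anticommutes with $\phi$, so its eigenvalues are $\pm\lambda_1,\dots,\pm\lambda_n$, with $\lambda_1\geq\dots\geq\lambda_n\geq0$. Set $\lambda=(\sum\lambda_i^2)^{1/2}$. Then \cite[Chapter 7]{blair}
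\begin{equation}\label{ric}
|\tau|_g^2=8\lambda^2,\qquad \Ric_g(R,R)=2n-2\lambda^2 .
\end{equation}
By an \emph{invariant measure} we mean a Borel probability measure preserved by $\Phi_s$. Almost everywhere for every such measure, the symplectic cocycle $d\Phi_s|_\zeta$ has Lyapunov exponents $\pm\chi_1,\dots,\pm\chi_n$, with $\chi_1\geq\dots\geq\chi_n\geq0$, and an Oseledets splitting. Let $\Lambda$ be the measurable endomorphism of $\zeta$ that multiplies each Oseledets space by its exponent. We write
\[
|\chi|=\Big(\sum\chi_i^2\Big)^{1/2},\qquad \chi_*=\max_{\mu\text{ invariant}}\int|\chi|\,d\mu .
\]

\begin{theorem}\label{T.main}
For every compatible metric $g_0$, equation \eqref{flow} has a unique smooth solution $g_t$ of compatible metrics starting at $g_0$. It is defined for all $t\geq0$ and has the following properties.
\begin{itemize}
\item[(i)] $\max_M|\Theta(g_t)|_{g_t}\leq(2t)^{-1/2}\max_M|\tau_0|_{g_0}$.
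\item[(ii)] The energy $E(g_t)$ decreases to
\[
\inf E=8\int_M(\chi_1^2+\dots+\chi_n^2)\,\vol .
\]
\item[(iii)] For every invariant measure $\mu$, as $t\to\infty$, we have $\lambda_i(t)\to\chi_i$ in $L^2(\mu)$ for all $i$, and $|S_t-\Lambda|_{g_t}\to0$ in $\mu$-measure. Moreover $\max_M\lambda(t)\to\chi_*$.
\item[(iv)] If $\alpha$ is K-contact, then $g_t$ converges in $C^\infty$ to a compatible metric with vanishing torsion.
\end{itemize}
\end{theorem}

\begin{remark}
Part (iv) carries out the heat flow approach of Chern and Hamilton in all dimensions. It also covers irregular K-contact forms, where almost all orbits are dense in tori, and it needs no Diophantine condition. For $n=1$ it is sharp (Corollary \ref{C.conv}). Part (iii) is reminiscent of the convergence of the Yang-Mills flow to the Harder-Narasimhan type \cite{dw}. Part (ii) shows that Hozoori's formula holds precisely when $\chi_1$ is constant almost everywhere, and Example \ref{Ex} shows that it fails in general.
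\end{remark}

By \eqref{ric}, the pointwise version of the Chern-Hamilton problem is the \emph{Ricci-Reeb realization problem}: which functions are of the form $\Ric_g(R,R)$? For $n=1$, Hozoori \cite{hozo1} realized every admissible function by a metric that is singular on a set of measure zero. For smooth metrics he solved the problem on algebraic Anosov manifolds \cite{hozo2}. Our second theorem applies to every contact form.

\begin{theorem}\label{T.ricci}
Let $f\in C^\infty(M)$ satisfy $f<2n$, and consider the conditions
\begin{itemize}
\item[(a)] $\int\sqrt{n-f/2}\;d\mu\geq\int|\chi|\,d\mu$ for every invariant measure $\mu$;
\item[(b)] either $n\geq2$, or the Euler class satisfies $2e(\zeta)=0$ in $H^2(M;\ZZ)$.
\end{itemize}
If $f=\Ric_g(R,R)$ for a compatible metric $g$, then {\rm(a)} and {\rm(b)} hold. Conversely, if {\rm(b)} holds and all the inequalities in {\rm(a)} are strict, then $f=\Ric_g(R,R)$ for a smooth compatible metric $g$.
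\end{theorem}

This describes exactly the interior in $C^\infty(M)$ of the set of realized functions. It does not decide the borderline functions, for which equality holds in (a) for some $\mu$, or which attain the value $2n$.

We read Lyapunov exponents as drifts of curves in a symmetric space, following Kaimanovich \cite{kai}. Metrics whose maximal displacement is close to the maximal drift were constructed with barycentres by Bochi and Navas \cite{bn}; see also \cite{bochi,kmp}. The mere existence of metrics with $\max\lambda$ close to $\chi_*$ is essentially contained in those works. Here such metrics are produced by the Chern-Hamilton flow. Our differential inequalities come from the theory of harmonic maps \cite{es,hart} and of convex gradient flows \cite{ags}. Theorem \ref{T.ricci} combines the flow with Gromov's convex integration \cite{gromov} and a corrugation of Kuiper type.

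Section \ref{S.prelim} sets up the geometry and proves two lemmas. Theorems \ref{T.main} and \ref{T.ricci} are proved in Sections \ref{S.main} and \ref{S.ricci}. Section \ref{S.appli} contains applications and examples.

\section{Preliminary results}\label{S.prelim}

In this section we turn a compatible metric into a family of curves in a nonpositively curved space. We then record the basic inequalities for the heat flow of such curves, and an identity for the energy.

Write $g=G+\alpha\otimes\alpha$, where $G$ is a symmetric form with kernel $\RR R$, that is, an inner product on $\zeta\cong TM/\RR R$. A prime denotes $\cL_R$. Then $\tau=G'$ and $S=\frac12G^{-1}G'$. The identity $\nabla R=-\phi+S$ (see \cite[Lemma 6.2]{blair}) gives
\begin{equation}\label{tension}
\Theta(g)=G''-G'G^{-1}G' .
\end{equation}

Let $\cP_x$ be the space of inner products on $\zeta_x$, with the Riemannian metric
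\[
\langle A,B\rangle_G=\tfrac18\tr(G^{-1}AG^{-1}B),
\]
norm $\norm\cdot$ and distance $d$. It is a Hadamard manifold, on which linear isomorphisms act isometrically. The covariant acceleration of a curve $u(s)$ is $D_su_s=u_{ss}-u_su^{-1}u_s$. With $\omega=\frac12d\alpha|_\zeta$, the compatible inner products form the fixed set $\cH_x$ of the isometric involution $\iota(G)=\omega^TG^{-1}\omega$. This set is totally geodesic. It is a copy of the Siegel space $\cH$, of dimension $N=n(n+1)$.

For $x\in M$ consider the curve
\begin{equation}\label{curve}
u_x(s)=(\Phi_s^*G)_x\in\cH_x .
\end{equation}
Its speed is $\lambda(\Phi_sx)$, and its acceleration is $(\Phi_s^*\Theta)_x$. Hence \eqref{flow} says that every curve $u_x$ solves the heat equation
\begin{equation}\label{heat}
u_t=D_su_s .
\end{equation}

The functions $a_L(x)=d(u_x(0),u_x(L))$ form a continuous subadditive cocycle, and $a_L(x)\leq\int_0^L\lambda(\Phi_sx)\,ds$. We have $a_L^2=\sum_{i=1}^n(\log\sigma_i)^2$, where $\sigma_1,\dots,\sigma_n$ are the $n$ largest singular values of $d\Phi_L|_{\zeta_x}$. Therefore, as $L\to\infty$,
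\begin{equation}\label{drift}
\frac{a_L}{L}\to|\chi|\quad\text{a.e. for every invariant measure},\qquad \max_M\frac{a_L}{L}\to\chi_* .
\end{equation}
The first limit is Oseledets' theorem. The second is the semi-uniform subadditive ergodic theorem \cite{sch,ss}: the uniform growth rate of a continuous subadditive cocycle over a compact space is the maximum of its growth rates for ergodic measures, and this maximum is attained. In particular, every compatible metric and every invariant measure satisfy
\begin{equation}\label{lower}
\int|\chi|\,d\mu\leq\int\lambda\,d\mu .
\end{equation}

Let $\square=\partial_t-\partial_s^2$. The linearization of \eqref{heat} at a solution $u$ is the operator
\[
\cJ W=D_tW-D_s^2W-\mathcal R(W,u_s)u_s
\]
on vector fields along $u$, where $\mathcal R$ is the curvature tensor of the target.

\begin{lemma}\label{L.heat}
Let $u(s,t)$ be a smooth solution of \eqref{heat} in a Hadamard manifold.
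\begin{itemize}
\item[(i)] $\square\norm W^2\leq-2\norm{D_sW}^2+2\langle\cJ W,W\rangle$ for every vector field $W$ along $u$.
\item[(ii)] $\square\norm{u_s}^2=-2\norm{u_t}^2$ and $\square\norm{u_t}^2\leq0$.
\item[(iii)] $\square\,\frac12d(u,q)^2\leq-\norm{u_s}^2$ for every point $q$.
\item[(iv)] If $v(s)$ is a piecewise smooth curve and $X=\exp_u^{-1}v$, then, away from the corners of $v$,
\[
\partial_t\norm X^2\leq-2\,\partial_s\langle X,u_s\rangle+\norm{v_s}^2-\norm{u_s}^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $\square\norm W^2=2\langle D_tW-D_s^2W,W\rangle-2\norm{D_sW}^2$, and $\langle\mathcal R(W,u_s)u_s,W\rangle\leq0$. This gives (i). The fields $u_s$ and $u_t$ lie in the kernel of $\cJ$, and the curvature term vanishes for $W=u_s$. This gives (ii). The left side of (iii) is minus the Hessian of $\frac12d(\cdot,q)^2$ evaluated on $u_s$, and this Hessian dominates the metric.

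For (iv), the first variation of distance gives
\[
\partial_t\norm X^2=-2\langle X,D_su_s\rangle=-2\,\partial_s\langle X,u_s\rangle+2\langle D_sX,u_s\rangle .
\]
The field $\partial_s\exp_u(\epsilon X)$ is a Jacobi field in $\epsilon\in[0,1]$, so its squared norm is convex in $\epsilon$. Its derivative at $\epsilon=0$, which is $2\langle D_sX,u_s\rangle$, is therefore at most $\norm{v_s}^2-\norm{u_s}^2$.
\end{proof}

At a point where the Oseledets splitting $\zeta=E_1\oplus\dots\oplus E_m$ exists, let $\kappa_1>\dots>\kappa_m$ be the distinct exponents. Put
\[
F_j^+=E_1\oplus\dots\oplus E_j,\qquad F_j^-=E_j\oplus\dots\oplus E_m .
\]
Let $\Psi^+_g$ be the $g$-symmetric operator equal to $\kappa_j$ on the orthogonal complement of $F^+_{j-1}$ in $F_j^+$. Define $\Psi_g^-$ in the same way, using the orthogonal complement of $F^-_{j+1}$ in $F_j^-$. Both operators have the same spectrum as $\Lambda$.

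\begin{lemma}\label{L.identity}
For every compatible metric $g$ and every invariant measure $\mu$,
\[
\int\lambda^2\,d\mu=\int|\chi|^2\,d\mu+\frac12\int|S-\Psi_g^\pm|_g^2\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $\pi_j$ be the orthogonal projection onto $F_j^+$. The logarithmic derivative in $s$ of the Jacobian of $d\Phi_s$ on $F^+_j(x)$ is $\tr(S\pi_j)(\Phi_sx)$. So the Birkhoff average of $\tr(S\pi_j)$ is $\sum_{i\leq j}\kappa_i\dim E_i$. Now $\Psi_g^+=\sum_j(\kappa_j-\kappa_{j+1})\pi_j$ with $\kappa_{m+1}=0$, and the coefficients are constant along orbits. Hence the bounded function $\tr(S\Psi_g^+)$ has Birkhoff average $\sum_j\kappa_j^2\dim E_j=2|\chi|^2$, and its integral is $2\int|\chi|^2d\mu$. Expand the square, using $|S|^2=2\lambda^2$ and $|\Psi_g^+|^2=2|\chi|^2$. The proof for $\Psi_g^-$ is the same.
\end{proof}

\section{Proof of Theorem \ref{T.main}}\label{S.main}

The proof has three steps. In Section \ref{SS.exist} we construct the flow and prove (i). In Section \ref{SS.limit} we compare it with broken geodesics and obtain (ii) and (iii). Section \ref{SS.K} gives the estimates transverse to the orbits that are needed for (iv). We set $A=\max_M\lambda(0)$.

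\subsection{Existence for all time}\label{SS.exist}

Let $k_t$ be the heat kernel of $\RR$. For functions and tensors on $M$ put
\[
P_tG=\int_\RR k_t(s)\,\Phi_s^*G\,ds .
\]
Let $B_k$ be the Banach space of $C^k$ sections $G$ of $\mathrm{Sym}^2\zeta^*$ such that $G'$ is also of class $C^k$. The norm of $\Phi_s^*$ on $C^k$ grows at most exponentially in $|s|$. Therefore $P_t$ is a strongly continuous semigroup on $B_k$. Moving the derivative onto $k_t$ shows that $P_t:C^k\to B_k$ has norm $O(t^{-1/2})$ as $t\to0$.

The map $G\mapsto G'G^{-1}G'$ is smooth from the positive definite elements of $B_k$ to $C^k$. By the contraction principle, the equation
\begin{equation}\label{duhamel}
G_t=P_tG_0-\int_0^tP_{t-r}\big(G_r'G_r^{-1}G_r'\big)\,dr
\end{equation}
has a unique maximal solution in $B_k$. While $G$, $G^{-1}$ and $G'$ are uniformly bounded, the Moser estimates give
\[
\norm{G'G^{-1}G'}_{C^k}\leq C_k(1+\norm G_{B_k}).
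\]
The Gronwall lemma with kernel $(t-r)^{-1/2}$ then bounds $\norm{G_t}_{B_k}$ on finite time intervals. So the maximal time does not depend on $k$, and the solution is smooth. It can be continued as long as $G$, $G^{-1}$ and $G'$ stay bounded. By \eqref{tension}, the smooth solutions of \eqref{duhamel} are exactly those of \eqref{flow}. The involution $\iota$ is a fibrewise isometry commuting with $\Phi_s^*$, so it maps solutions to solutions. By uniqueness, $g_t$ remains compatible.

Lemma \ref{L.heat}(ii), read on $M$, says that
\begin{equation}\label{bochner}
(\partial_t-R^2)\lambda^2=-2\norm\Theta^2,\qquad(\partial_t-R^2)\norm\Theta^2\leq0 .
\end{equation}
By the maximum principle, $\lambda$ and $\norm\Theta=\norm{\partial_tG}$ are bounded by their initial maxima. Hence $e^{-Ct}G_0\leq G_t\leq e^{Ct}G_0$, and $G_t'$ is bounded on finite time intervals. So the solution exists for all $t\geq0$. Finally, $(\partial_t-R^2)(\lambda^2+2t\norm\Theta^2)\leq0$, so
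\begin{equation}\label{decay}
\lambda^2+2t\norm\Theta^2\leq A^2 .
\end{equation}
This proves (i).

\subsection{The limit of the torsion}\label{SS.limit}

In this subsection $a_L$ refers to the initial metric $g_0$. The following estimate is the main step.

\begin{proposition}\label{P.key}
For every invariant measure $\mu$ and all $L,t>0$,
\[
\int\lambda(t)^2\,d\mu\leq\int\Big(\frac{a_L}{L}\Big)^2d\mu+\frac{A^2L^2}{t}.
\]
\end{proposition}

\begin{proof}
Fix $x$, and let $u(s,t)$ be the curve \eqref{curve} of $g_t$. Let $v$ be the broken geodesic with $v(jL)=u(jL,0)$ for $j\in\ZZ$, parametrized with constant speed on each interval $[jL,(j+1)L]$. This speed is $a_L(\Phi_{jL}x)/L\leq A$. The field $X=\exp_u^{-1}v$ satisfies $\norm X\leq AL$ at time $0$. By \eqref{decay}, it satisfies $\norm X\leq AL+A\sqrt{2t}$ at time $t$.

Integrate Lemma \ref{L.heat}(iv) over $[0,kL]\times[0,t]$, where $k$ is a positive integer. The function $\langle X,u_s\rangle$ is continuous across the corners of $v$. Its boundary values are bounded independently of $k$ and $x$. We obtain
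\[
\int_0^t\!\!\int_0^{kL}\lambda(r)^2(\Phi_sx)\,ds\,dr\leq tL\sum_{j=0}^{k-1}\Big(\frac{a_L(\Phi_{jL}x)}{L}\Big)^2+kL\,A^2L^2+C,
\]
where $C$ depends only on $A$, $L$ and $t$. Integrate against $\mu$, divide by $kL$, and let $k\to\infty$:
\[
\int_0^t\!\!\int\lambda(r)^2\,d\mu\,dr\leq t\int\Big(\frac{a_L}{L}\Big)^2d\mu+A^2L^2 .
\]
By \eqref{bochner} and the invariance of $\mu$, the function $r\mapsto\int\lambda(r)^2d\mu$ is nonincreasing. The proposition follows.
\end{proof}

Let first $t\to\infty$ and then $L\to\infty$. By \eqref{drift} and dominated convergence, $\lim_t\int\lambda(t)^2d\mu\leq\int|\chi|^2d\mu$. Lemma \ref{L.identity} gives the opposite inequality for every compatible metric. Taking for $\mu$ the normalized volume proves (ii). For every invariant $\mu$ the lemma also gives
\begin{equation}\label{psi}
\int|S_t-\Psi^\pm_{g_t}|^2_{g_t}\,d\mu\longrightarrow0 .
\end{equation}
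The Hoffman-Wielandt inequality $2\sum(\lambda_i-\chi_i)^2\leq|S-\Psi_g^+|_g^2$ shows that $\lambda_i(t)\to\chi_i$ in $L^2(\mu)$.

To recover $\Lambda$, consider the compact space of pairs $(\Psi^+,\Psi^-)$ of symmetric operators on $\RR^{2n}$ that both have a given spectrum with multiplicities. Such a pair determines flags $F_j^+$ and $F_j^-$ by summing eigenspaces. Near the diagonal these flags are transverse. There, the operator equal to $\kappa_j$ on $F_j^+\cap F_j^-$ is a continuous function of the pair, and on the diagonal it equals $\Psi^+$. Apply this in $g_t$-orthonormal bases. At a given point, $|\Psi^+_{g_t}-\Psi^-_{g_t}|_{g_t}\to0$ along a sequence of times then implies $|\Psi^+_{g_t}-\Lambda|_{g_t}\to0$ along that sequence. Every sequence of times tending to infinity has a subsequence along which the integrands in \eqref{psi} tend to zero almost everywhere. Hence $|S_t-\Lambda|_{g_t}\to0$ in measure.

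It remains to treat the maximum of $\lambda$. By \eqref{lower}, $\max\lambda(t)\geq\chi_*$. By \eqref{bochner} and the maximum principle on each orbit, $\lambda(t+r)^2\leq P_r(\lambda(t)^2)$. For any points $x_r$, every weak limit as $r\to\infty$ of the probability measures $f\mapsto(P_rf)(x_r)$ is invariant, because $\norm{k_r(\cdot+s)-k_r}_{L^1}\to0$ for fixed $s$. Therefore
\[
\limsup_{r\to\infty}\,\max_M\lambda(r)^2\leq\sup_\mu\int\lambda(t)^2d\mu\leq\max_M\Big(\frac{a_L}L\Big)^2+\frac{A^2L^2}{t}.
\]
Let $t\to\infty$ and then $L\to\infty$. By \eqref{drift}, this completes the proof of (iii).

\begin{remark}\label{R.time}
The construction of the flow and the proof that $\max\lambda(t)\to\chi_*$ apply unchanged when $R$ is replaced by $V=R/\varrho$, for a positive smooth function $\varrho$. Indeed, the flow of $V$ preserves $d\alpha$ and the line field $\RR R$. So it acts symplectically on $TM/\RR R\cong\zeta$, and this is all that was used. Since $G$ annihilates $R$, we have $\cL_VG=G'/\varrho$.
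\end{remark}

\subsection{Smooth convergence in the K-contact case}\label{SS.K}

Let $g_*=G_*+\alpha\otimes\alpha$ be a compatible metric preserved by $\Phi_s$. Take a small closed disc $D$ transverse to $R$, a symplectic trivialization of $\zeta|_D$, and global coordinates on $\cH$. Set
\[
u(y,s,t)=(\Phi_s^*G_t)_y,\qquad y\in D .
\]
Equation \eqref{heat} becomes $u_t=u_{ss}+\Gamma(u)(u_s,u_s)$, where $\Gamma$ denotes the Christoffel symbols. The maps $\Phi_s$ are isometries of $g_*$. Hence all derivatives of $u$ are bounded on $D\times\RR\times[0,T]$ for each finite $T$. So the maximum principle for $\square$ applies, for each fixed $y$, to all the functions considered below.

Let $\partial^\gamma$ denote coordinate derivatives in the variables $(y,s)$, and put $Q_k=\sum_{|\gamma|\leq k}|\partial^\gamma u_s|^2$. We prove by induction on $k$:
\begin{itemize}
\item[$(*_k)$] the derivatives $\partial^\gamma u$ with $|\gamma|\leq k$ are bounded on $D\times\RR\times[0,\infty)$, and there is a bounded smooth function $F_k\geq0$ with $\square F_k\leq-Q_k$.
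\end{itemize}
For $k=0$, Lemma \ref{L.heat}(iii) shows that $d(u,G_*(y))^2$ is bounded. So $u$ stays in a compact set, and a constant multiple of this function serves as $F_0$.

Assume $(*_{k-1})$, and let $W=\partial^\gamma u$ with $|\gamma|=k$, regarded as a vector field along $u$. Apply $\partial^\gamma$ to the equation. The terms in which all $k$ derivatives fall on a single occurrence of $u$ make up $\cJ W$. Every other term is a bounded coefficient times a product of two factors $\partial^{\gamma'}u_s$ with $|\gamma'|\leq k-1$. Thus $\norm{\cJ W}\leq CQ_{k-1}$, and Lemma \ref{L.heat}(i) gives
\begin{equation}\label{W}
\square\norm W^2\leq-2\norm{D_sW}^2+C\norm W\,Q_{k-1}.
\end{equation}
The function $w=(1+\norm W^2)^{1/2}$ satisfies
\[
\square w=\frac{\square\norm W^2}{2w}+\frac{\langle W,D_sW\rangle^2}{w^3}\leq CQ_{k-1}.
\]
So $\square(w+CF_{k-1})\leq0$, and $W$ is bounded for all time. It follows that $|\partial_sW|^2\leq C(\norm{D_sW}^2+Q_0)$. By \eqref{W}, we may take
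\[
F_k=C_1\sum_{|\gamma|=k}\norm{\partial^\gamma u}^2+C_2F_{k-1}
\]
with $C_2\gg C_1\gg1$. This proves $(*_k)$.

Finitely many flow boxes cover $M$, so $G_t$ and $G_t^{-1}$ are bounded in every $C^k(M)$. Along some sequence of times, $g_t$ converges smoothly to a compatible metric $g_\infty$. By (ii), $E(g_\infty)=\inf E=0$, so $g_\infty$ has vanishing torsion. Lemma \ref{L.heat}(iii) now shows that $\max_Md(G_t,G_\infty)$ is nonincreasing. Hence $g_t\to g_\infty$ uniformly, and in $C^\infty$ by the bounds above. This proves (iv) and finishes the proof of Theorem \ref{T.main}.

\section{Proof of Theorem \ref{T.ricci}}\label{S.ricci}

Put $\varrho=\sqrt{n-f/2}>0$. By \eqref{ric}, the equation to be solved is $\lambda=\varrho$. It prescribes the speed of all the curves \eqref{curve}. We use the flow to make the speed smaller than $\varrho$, then convex integration to make it positive, and finally exact corrugations to raise it to $\varrho$.

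\subsection{The necessary conditions and a strict subsolution}

The torsion is a section of the bundle $\mathcal E_G$ with fibres $T_{G(x)}\cH_x$. This bundle has rank $N=n(n+1)$. For $n\geq2$ we have $N>2n+1$, so it has a nowhere vanishing section. For $n=1$ it is the bundle of trace-free symmetric forms on $\zeta$, whose Euler class is $\pm2e(\zeta)$. Thus (b) holds if and only if $\mathcal E_G$ has a nowhere vanishing section. Together with \eqref{lower}, this proves that (a) and (b) are necessary.

Now assume (b) and the strict inequalities in (a). The ergodic measures of $V=R/\varrho$ are the normalizations of the measures $\varrho\mu$, with $\mu$ ergodic for $R$. The corresponding exponents are $\chi_i/\int\varrho\,d\mu$. The maximum defining $\chi_*$ for $V$ is attained at one of these measures, so it is smaller than $1$. By Remark \ref{R.time}, the heat flow associated with $V$ produces a compatible metric $\bar G$ whose speed $\bar\lambda$ satisfies $\bar\lambda<\varrho$ everywhere.

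Fix a smooth function $a$ with $\bar\lambda<a<\varrho$. Fix $\ell>0$ such that $2\ell$ is smaller than the period of every closed orbit, and $\delta>0$ with $2\delta<\ell\min(a-\bar\lambda)$. We shall make finitely many modifications, each arbitrarily small in $C^0$. So we can require that $\max_Md(G,\bar G)<\delta$ throughout. If moreover $\lambda>a$, then
\begin{equation}\label{slack}
d(u_x(0),u_x(\ell))\leq\int_0^\ell\bar\lambda(\Phi_sx)\,ds+2\delta<\int_0^\ell\lambda(\Phi_sx)\,ds\qquad\text{for all }x .
\end{equation}
In that case no arc $u_x|_{[0,\ell]}$ is a reparametrized geodesic.

Each modification is supported in a flow box, with coordinates $x=(y,s)$ and $R=\partial_s$. We trivialize $\zeta$ symplectically and invariantly under the flow, and identify $\cH$ with $\RR^N$ by a global chart. A compatible metric on the box is then a map $u(y,s)\in\cH$, and $\lambda=\norm{u_s}$.

\subsection{Removing the zeros of the torsion}

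We use the loop lemma of convex integration \cite[\S2.4]{gromov}, in the smooth form given in \cite{dmn}.

\begin{lemma}[Gromov]\label{L.loops}
Let $U$ be an open box, and let $\Omega\subset U\times\RR^N$ be open with connected fibres $\Omega_x$. Let $\beta,w:U\to\RR^N$ be smooth maps such that $\beta(x)\in\Omega_x$ and $w(x)$ lies in the convex hull of $\Omega_x$. Assume that $\beta=w$ near a compact set $K$. Then there is a smooth map $\gamma:U\times[0,1]\times\RR/\ZZ\to\RR^N$ with $\gamma(x,\cdot,\cdot)\in\Omega_x$,
\[
\gamma(x,0,\cdot)=\beta(x),\qquad\int_0^1\gamma(x,1,\vartheta)\,d\vartheta=w(x),
\]
and $\gamma(x,\cdot,\cdot)=\beta(x)$ for $x$ near $K$.
\end{lemma}

\begin{lemma}\label{L.zeros}
There are compatible metrics arbitrarily $C^0$-close to $\bar G$ with $a<\lambda<\varrho$.
\end{lemma}

\begin{proof}
Cover $M$ by compact sets $K_1,\dots,K_m$, each contained in an open flow box. We construct inductively a metric $G$ with $\lambda<\varrho$, and a section $\beta$ of $\mathcal E_G$ with $a<\norm\beta<\varrho$, such that $\beta=G'$ near $K_1\cup\dots\cup K_i$. For $i=0$, take $\bar G$ and a rescaled nowhere vanishing section.

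For the step from $i-1$ to $i$, work in the box $U\supset K_i$. Choose compactly supported cutoffs $\psi_0,\psi_1:U\to[0,1]$, with $\psi_1=1$ near $K_i$ and $\psi_0=1$ near $\supp\psi_1$. The shell
\[
\Omega_x=\{v:\ a(x)<\norm v_{u(x)}<\varrho(x)\}
\]
is connected because $N\geq2$. Its convex hull is the open ball of radius $\varrho(x)$. Apply Lemma \ref{L.loops} with $w=u_s$ and $K=(K_1\cup\dots\cup K_{i-1})\cap\supp\psi_0$. For large $\kappa$ set
\begin{align*}
\tilde u(x)&=u(x)+\frac{\psi_0(x)}{\kappa}\int_0^{\kappa s}\big(\gamma(x,1,\vartheta)-w(x)\big)\,d\vartheta,\\
\tilde\beta(x)&=\gamma(x,\psi_1(x),\kappa s)+\psi_1(x)\big(\tilde u_s(x)-\gamma(x,1,\kappa s)\big).
\end{align*}
The integrand is periodic with mean zero. Hence $\tilde u-u=O(1/\kappa)$ and
\[
\tilde u_s=(1-\psi_0)w+\psi_0\,\gamma(x,1,\kappa s)+O(1/\kappa).
\]
By convexity of the ball, $\norm{\tilde u_s}<\varrho$ for large $\kappa$. The second term of $\tilde\beta$ is $O(1/\kappa)$, so $a<\norm{\tilde\beta}<\varrho$. The pair $(\tilde u,\tilde\beta)$ equals $(u,\beta)$ outside $\supp\psi_0$ and near $K$. Also $\tilde\beta=\tilde u_s$ near $K_i$. This completes the induction, and at the end $\beta=G'$ everywhere.
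\end{proof}

\subsection{Reaching the prescribed speed}

The following lemma raises the speed by an exactly prescribed amount. We corrugate in the first half of a flow box, and correct the resulting displacement in the second half without changing the speed.

\begin{lemma}\label{L.exact}
Let $D$ be a closed disc, and let $u:D\times[0,2\ell]\to\cH$ be smooth with $\sigma=\norm{u_s}>0$. Assume that none of the arcs $u(y,\cdot)|_{[\ell,2\ell]}$ is a reparametrized geodesic. Let $\psi$ be a smooth function with compact support in $\operatorname{int}D\times(0,\ell)$. Then there are smooth maps $\tilde u$, arbitrarily $C^0$-close to $u$ and equal to $u$ near the boundary of the box, with $\norm{\tilde u_s}=\sigma e^{\psi^2}$.
\end{lemma}

\begin{proof}
Choose a smooth orthonormal frame $O(q):\RR^N\to T_q\cH$, and write $u_s=\sigma O(u)\nu$ with $|\nu|=1$. Since the box is contractible and $N\geq2$, there is a smooth unit vector $\nu^\perp(y,s)$ orthogonal to $\nu$.

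\emph{The correction.} For a smooth field $v(y,s)$ orthogonal to $\nu$, consider on $[\ell,2\ell]$ the equation
\begin{equation}\label{control}
\tilde u_s=\sigma\,O(\tilde u)\,\frac{\nu+v}{|\nu+v|}.
\end{equation}
All its solutions have speed $\sigma$. Fix $y$ and the initial value $u(y,\ell)$. We claim that the endpoint $\tilde u(2\ell)$ has surjective derivative with respect to $v$ at $v=0$.

The linearized equation for the variation $W$ is
\[
D_sW=\sigma(\nabla_WO)\nu+\sigma O(u)v,\qquad W(\ell)=0 .
\]
The term $(\nabla_WO)\nu$ is orthogonal to $u_s$, because $O\nu$ has unit length at every point of $\cH$. So, as $v$ varies, $W$ runs over all fields with $W(\ell)=0$ and $D_sW\perp u_s$. Suppose that a unit vector is orthogonal to all the values $W(2\ell)$. Its parallel transport along the arc is then orthogonal to every field normal to $u_s$, so it is everywhere tangent to the arc. The arc is thus a reparametrized geodesic, contrary to the hypothesis. This proves the claim.

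By approximation in $L^1$, fields $v$ supported in $\ell<s<2\ell$ suffice. By compactness of $D$, finitely many smooth such fields $v_1,\dots,v_r$ suffice for all $y$. Take $v=\sum p_jv_j$. Choose a right inverse, smooth in $y$, of the derivative of the endpoint with respect to $p\in\RR^r$, and let $p$ vary in its image. The implicit function theorem gives a smooth map $p(y,q)$, defined for $q$ uniformly close to $u(y,\ell)$, with two properties. First, $p(y,u(y,\ell))=0$. Second, the solution of \eqref{control} with parameter $p(y,q)$ and initial value $q$ ends at $u(y,2\ell)$.

\emph{The corrugation.} Let $J_0(b)=\frac1{2\pi}\int_0^{2\pi}\cos(b\sin\vartheta)\,d\vartheta$ be the Bessel function, and $j_0$ its first positive zero. The function $-\log J_0$ is even and has a nondegenerate minimum at $0$. It has positive derivative on $(0,j_0)$ and tends to infinity at $j_0$. So its signed square root is a diffeomorphism from $(-j_0,j_0)$ onto $\RR$. Hence there is a smooth function $b(y,s)$, vanishing where $\psi$ does, with $J_0(b)=e^{-\psi^2}$. Put
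\[
\tilde\sigma=\sigma e^{\psi^2},\qquad\nu_\kappa=\cos(b\sin\kappa s)\,\nu+\sin(b\sin\kappa s)\,\nu^\perp .
\]
On $[0,\ell]$ solve $\tilde u_s=\tilde\sigma O(\tilde u)\nu_\kappa$ with $\tilde u(y,0)=u(y,0)$. The solution has speed $\tilde\sigma$, so it stays in a compact set independent of $\kappa$. In coordinates,
\[
\tilde u-u=\int_0^s\tilde\sigma\,\big(O(\tilde u)-O(u)\big)\nu_\kappa+\int_0^sO(u)\,(\tilde\sigma\nu_\kappa-\sigma\nu).
\]
The last integrand has mean zero in the fast variable $\kappa s$, so its integral is $O(1/\kappa)$. By Gronwall's lemma, $\tilde u-u=O(1/\kappa)$ on $D\times[0,\ell]$.

For large $\kappa$, continue $\tilde u$ to $[\ell,2\ell]$ by \eqref{control} with parameter $p(y,\tilde u(y,\ell))$. The two differential equations agree near $s=\ell$, so $\tilde u$ is smooth. It converges uniformly to $u$ as $\kappa\to\infty$. Near $s=0$ and near $s=2\ell$, the maps $\tilde u$ and $u$ solve the same equation and agree at the endpoint, so they coincide. For $y$ near $\partial D$ there is no corrugation and $p=0$, so they coincide there too.
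\end{proof}

Start with a metric given by Lemma \ref{L.zeros}, and let $\sigma_0$ be its speed. By the choice of $\ell$, there are finitely many embedded flow boxes $D_i\times[0,2\ell]$ such that the sets $\operatorname{int}D_i\times(0,\ell)$ cover $M$. Choose smooth functions $\eta_i$, compactly supported in these sets, with $\sum\eta_i^2=1$. Put $\psi_i=\eta_i\sqrt{\log(\varrho/\sigma_0)}$, and apply Lemma \ref{L.exact} in the boxes one after another. The speed never decreases and $G$ stays within $\delta$ of $\bar G$. So \eqref{slack} supplies the hypothesis of the lemma at every step. The final speed is $\sigma_0\exp(\sum\psi_i^2)=\varrho$. This proves Theorem \ref{T.ricci}.

\section{Applications}\label{S.appli}

We first compare the infimum of the energy with entropy. Let $h$ be the entropy of the Reeb flow for the normalized volume, and $h_{\rm top}$ its topological entropy.

\begin{corollary}\label{C.entropy}
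In every dimension, $\inf E\leq8h_{\rm top}^2\Vol(M)$. For $n=1$ we also have $\inf E\geq8h^2\Vol(M)$, with equality if and only if $\chi_1$ is constant almost everywhere.
\end{corollary}

\begin{proof}
By Pesin's formula \cite{pesin}, the entropy of an absolutely continuous invariant measure is the integral of $\sum\chi_i$. If the invariant set $\{\sum\chi_i>h_{\rm top}\}$ had positive volume, the normalized volume on it would violate the variational principle. So $|\chi|\leq\sum\chi_i\leq h_{\rm top}$ almost everywhere, and Theorem \ref{T.main}(ii) gives the upper bound. The lower bound and its equality case follow from Pesin's formula and the Cauchy-Schwarz inequality.
\end{proof}

The generalized Chern-Hamilton conjecture, disproved in \cite{mps,hozo2}, asked for a minimizer when the contact form is also allowed to vary. The next corollary settles this minimization problem in all dimensions. For $n=1$, Hozoori \cite{hozo2} observed that the vanishing of the infimum would follow from his conjectural formula.

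\begin{corollary}
Let $(M,\zeta)$ be a closed cooriented contact manifold. The infimum of $E$ over all contact forms for $\zeta$ of volume one, and all their compatible metrics, is zero. It is attained if and only if $\zeta$ has a K-contact form.
\end{corollary}

\begin{proof}
By \cite{aass}, $\zeta$ has contact forms of volume one with arbitrarily small topological entropy. Apply Corollary \ref{C.entropy}.
\end{proof}

The following construction gives two examples. In the first, both bounds of Corollary \ref{C.entropy} are equalities with a positive value, although the flow is not Anosov. In the second, Hozoori's formula fails.

\begin{example}\label{Ex}
Let $\Gamma\subset PSL(2,\RR)$ be a torsion-free cocompact lattice. On $\Gamma\backslash PSL(2,\RR)$ take for $\alpha$ the upper left entry of the Maurer-Cartan form. Its Reeb flow is a geodesic flow with exponents $\pm2$. After a left translation, a neighbourhood of a closed orbit is parametrized by
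\[
\begin{pmatrix}e^z&0\\0&e^{-z}\end{pmatrix}\begin{pmatrix}\sqrt{1+xy}&x\\y&\sqrt{1+xy}\end{pmatrix},
\]
with $z$ taken modulo the period. In the polar coordinates $x+iy=\sqrt{2I}\,e^{i\vartheta}$ we find
\[
\alpha=(1+2xy)\,dz+\tfrac12(y\,dx-x\,dy)=(1+2I\sin2\vartheta)\,dz-I\,d\vartheta .
\]
This expression is a contact form across $I=0$, and it is invariant under $(I,\vartheta)\mapsto(-I,-\vartheta)$. Take the two orbits given by one closed geodesic with its two orientations. Replace each by the torus $I=0$, and glue the two tori by this symmetry. The result is a closed contact manifold $M_0$ with an invariant torus $\Sigma$.

On $M_0\setminus\Sigma$ the flow is the geodesic flow with two orbits removed. On $\Sigma$ it has zero entropy, as does every flow on a surface \cite{young}. So $h=h_{\rm top}=2$. On $\Sigma$ we have $\dot z=1$ and $\dot\vartheta=2\sin2\vartheta$. The invariant vector field $\sin2\vartheta\,\partial_\vartheta$ tends to zero in both time directions, so the flow is not Anosov. Thus the Anosov hypothesis cannot be dropped from Foulon's theorem \cite{foulon} that a contact Anosov $3$-flow with $h=h_{\rm top}$ is algebraic. By \cite{mps}, $M_0$ has no smooth critical metric. However, the value $\inf E=32\Vol(M_0)$ is attained by the locally homogeneous critical metric on $M_0\setminus\Sigma$.

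Near $\Sigma$ we can write $\alpha=\rho(\xi,\vartheta)(\cos\xi\,dz-\sin\xi\,d\vartheta)$, where $\tan\xi=I/(1+2I\sin2\vartheta)$ and $\rho>0$. Cut along $\Sigma$ and insert a collar $0\leq\xi\leq2\pi$. On it use the same formula, with any positive function $\rho(\xi,\vartheta)$ having the given germ at both ends. The collar is invariant. Its flow commutes with $\partial_z$, so it is an isometric circle extension of a flow on an annulus and has zero entropy. By Pesin's formula, $\chi_1=0$ almost everywhere on the collar, while $\chi_1=2$ almost everywhere outside it. On this manifold $\inf E>8h^2\Vol$.
\end{example}

Next we show that the hypothesis of Theorem \ref{T.main}(iv) cannot be weakened in dimension three.

\begin{corollary}\label{C.conv}
For $n=1$, the Chern-Hamilton flow converges in $C^\infty$ for every initial metric if and only if $\alpha$ is Sasakian.
\end{corollary}

\begin{proof}
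One implication is Theorem \ref{T.main}(iv). Conversely, a smooth limit is critical by Theorem \ref{T.main}(i). If $\alpha$ is not Sasakian, then by \cite{mps} the Reeb flow is algebraic Anosov, and the critical metric is $G=\eta_u^2+\eta_s^2$. Here $\eta_u$ and $\eta_s$ are defined up to sign, with $\eta_u'=c\,\eta_u$ and $\eta_s'=-c\,\eta_s$ for a constant $c>0$. By \eqref{tension}, the solution starting at $e^{2f}\eta_u^2+e^{-2f}\eta_s^2$ is given by the same formula with $f$ replaced by $P_tf$. By ergodicity, $P_tf$ converges in $L^2$ to the mean of $f$. On the other hand, its average over each closed orbit is constant in $t$. If $f$ has different averages on two closed orbits, the flow does not converge uniformly.
\end{proof}

Finally, when only the contact structure is fixed, the dynamical obstruction in Theorem \ref{T.ricci} disappears.

\begin{corollary}
Let $(M,\zeta)$ be a closed cooriented contact manifold, and let $f<2n$ be a smooth function. If $n\geq2$, then $f=\Ric_g(R,R)$ for some contact form defining $\zeta$ and some compatible metric $g$. If $n=1$, this holds if and only if $2e(\zeta)=0$.
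\end{corollary}

\begin{proof}
Replacing $\alpha$ by $C\alpha$, for a constant $C>0$, divides the Lyapunov exponents by $C$. For large $C$ all the inequalities in Theorem \ref{T.ricci}(a) are strict.
\end{proof}

\end{document}
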